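# Minimizing a sum of submodular functions at the cost of minimizing each summand

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F=\sum_iF_i$, where each $F_i$ is a polynomially bounded integer submodular function of $k_i$ elements, and let $m=\sum_ik_i$. We minimize $F$ with $\tilde O(k_i^2)$ evaluations of each $F_i$ and $m^{o(1)}\sum_ik_i^3$ further time. The same bounds hold for the parametric problem at inverse-polynomial accuracy. Up to subpolynomial factors, this is the best known cost of minimizing the summands separately. For summands of size $k$ given by evaluation oracles, it improves the bound of Axiotis, Karczmarz, Mukherjee, Sankowski and Vladu by a factor of $k^4/m^{o(1)}$.

## 1. Results

Let $V=V_1\cup\dots\cup V_r$, $n=|V|$, $k_i=|V_i|\ge1$ and $m=\sum_ik_i$. We minimize
$$F(S)=\sum_{i=1}^rF_i(S\cap V_i),$$
where each $F_i:2^{V_i}\to\mathbb Z$ is submodular, $F_i(\emptyset)=0$, and $|F_i|\le U=m^{O(1)}$. The notation $\tilde O$ hides powers of $\log m$.

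### Previous work

Axiotis et al. [1] solve this problem and its parametric version in time
$$\tilde O\Big(\max_ik_i^2\cdot\Big(\sum_ik_i^2\,\mathcal O_i+T_{\rm maxflow}\big(n,\,n+\textstyle\sum_ik_i^2\big)\Big)\log\tfrac1\varepsilon\Big).\tag{1}$$
Here $\mathcal O_i$ is the time to minimize $F_i$ plus a linear function.

Maximum flow now takes almost-linear time [2]. The best known bound for minimizing a general submodular function of $k$ elements is $\tilde O(k^2)$ evaluations and $\tilde O(k^3)$ further time. It is due to Lee, Sidford and Wong [3], and was recently made strongly polynomial by Ene and Nguyen [4].

Dong, Jiang, Lee, Padmanabhan and Ye [5] reduced the number of evaluations for the decomposable problem, but with an unspecified polynomial running time. Recent algorithms for sparse convex sums [6] concern constant-size supports with given barriers.

When all $k_i=k$, the bounds are as follows.

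| Algorithm | Evaluations of summands | Further time |
|---|---|---|
| Cutting planes on $F$ [3] | $\tilde O(nrk)$ | $\tilde O(n^3+nrk)$ |
| [1], using [2] and [3] | $\tilde O(rk^6)$ | $\tilde O(rk^7)+rk^4m^{o(1)}$ |
| Dong et al. [5] | $\tilde O(rk^2)$ | $\mathrm{poly}(m)$ |
| **This paper** | $\tilde O(rk^2)$ | $rk^3m^{o(1)}$ |

### New results

**Theorem 1.** A randomized algorithm computes, with high probability, the inclusion-minimal minimizer of $F$ and the exact minimum-norm point of its base polytope. It evaluates each $F_i$ only $\tilde O(k_i^2)$ times and uses $m^{o(1)}\sum_ik_i^3$ further time.

**Theorem 2.** For $v\in V$, let $\psi_v$ satisfy $m^{-O(1)}\le\psi_v''\le m^{O(1)}$ and $|\psi_v'(0)|\le m^{O(1)}$, with $\psi_v'$ computable in constant time. Let $\varepsilon\ge m^{-O(1)}$. Within the bounds of Theorem 1 one can compute, with high probability, a vector $x\in\mathbb R^V$ such that for every $\lambda\in\mathbb R$ the set $\{v:x_v\ge\lambda\}$ minimizes $F(S)+\sum_{v\in S}\psi_v'(\lambda)$ up to additive error $\varepsilon$.

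These results also improve (1) in its own oracle model. One call to the minimization oracle can evaluate $F_i$, and $\mathcal O_i\ge k_i$. Our total time is therefore at most $m^{o(1)}\sum_ik_i^2\mathcal O_i$, without the factor $\max_ik_i^2$. Lowering either exponent in Theorem 1 would improve general submodular minimization, which is the case $r=1$.

**Scope.** We count unit-cost real arithmetic, including square roots and uniform and Gaussian sampling. Unlike [1], we use a dynamic graph data structure in place of a black-box maximum flow routine, and Theorem 2 assumes inverse-polynomial $\varepsilon$. For the standard penalty $\psi'_v(\lambda)=\lambda$, the minimum-norm point of Theorem 1 solves the parametric problem exactly.

### Approach

As in [2], we decrease a potential by pushing flow around cycles. Three ingredients keep each summand cheap.

1. A local model of its base polytope changes only $\tilde O(k_i)$ times. It uses a variant of Vaidya's volumetric potential [7] and lazy rank-one updates in the style of Karmarkar.
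2. A Gaussian comparison inequality lets a sparse graph stand in for this model.
3. A second model skips most oracle calls and certifies the skipped queries on average. The idea of using inner and outer approximations to avoid queries comes from [5].

## 2. Conventions and cited tools

Assume $m$ exceeds a sufficiently large constant. Put
$$L=\lceil\log^2m\rceil,\qquad\rho=(mU)^{-20}.$$
"W.h.p." means with probability $1-m^{-\omega(1)}$. Write $\|x\|_H=(x^\top Hx)^{1/2}$. For a pair $e=(u,v)$, write $\chi_e=\chi_{uv}=\mathbf 1_u-\mathbf 1_v$.

**(T1) Base polytopes** [8]. Let $B_i$ be the base polytope of $F_i$. Its points have coordinates in $[-2U,2U]$, and the greedy algorithm optimizes a linear function over it with $k_i$ evaluations. The base polytope of $F$ is $\sum_iB_i$. If $w^*$ is its minimum-norm point, then $\{v:w_v^*<0\}$ is the minimal minimizer of $F$. Every lower level set $S$ of $w^*$ has $w^*(S)=F(S)$, so each $w_v^*$ is a fraction with denominator at most $n$.

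**(T2) Spanners** [9]. Given a metric on $k\le m$ points, one can w.h.p. find at most $kL$ pairs in $\tilde O(k^2)$ time with the following property. Any two points are joined by a path of at most two of these pairs, of length $O(\log m)$ times their distance. The path can be found in $O(L)$ time.

**(T3) Borell's lemma** [10]. Let $G$ be a centered Gaussian vector and $S$ a closed symmetric convex set. If $\Pr[G\in S]\ge3/4$, then $\Pr[G\notin tS]\le3^{-t/2}$ for $t\ge1$.

**(T4) Dynamic minimum-ratio cycles** [11, Section 3]; see also [12]. Consider a multigraph with $\tilde O(m)$ vertices and edges at any time. Its oriented edges have lengths $\ell_e>0$ and gradients $g_e$, with $\ell_e,1/\ell_e,|g_e|\le m^{O(1)}$. There is $\kappa=m^{-o(1)}\le1$ such that, for any fixed $\eta\in[1/m,1]$, a deterministic structure maintains edge flows $\varphi_e$ under these operations:

- Insert an edge with zero flow, delete an edge, or read the flow on an edge.
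- **Step.** Either add a circulation $\Delta$ with $\langle g,\Delta\rangle=-\kappa\eta$ and $\sum_e\ell_e|\Delta_e|\le\eta$, or answer *stuck*. The latter certifies that $\langle g,\Delta\rangle\ge-\sum_e\ell_e|\Delta_e|$ for every circulation $\Delta$.

After a Step it *reports* every edge for which $\ell_e\varphi_e$ has changed by more than $\eta$ since its insertion or last report. It reports only edges for which that change is at least $\eta/2$. Any $T$ operations take $(m+T)m^{o(1)}$ time.

This is the fully dynamic cycle structure of [11], combined with the flow maintenance of Theorem 3.6 there. Flows are stored in link-cut trees on a forest with $m^{o(1)}$ copies of each edge, and an edge is read by summing its copies. To obtain our reporting rule, run the change detector with threshold $\eta/2$ and discard false alarms by reading the flow. Periodic rebuilding allows arbitrarily long sequences of operations.

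## 3. Frames

Let $X\subseteq\mathbb R^{d-1}$ be a convex set of vectors of norm $m^{O(1)}$, where $d\le m+2$. Let $K$ be the cone generated by $\{1\}\times X$. The added coordinate has index $0$.

**Lemma 3.** There are absolute constants $c,c'\in(0,1)$ and a deterministic structure, called a *frame*, as follows. It is initialized in $O(d^2)$ time at a point $y\in K$. It maintains $y$, a matrix $H\succ0$ and a vector $s$, and it has a potential $\Psi$.

The operation $\mathrm{Update}(\delta,a)$ replaces $y$ by $y+\delta$. It requires $\|\delta\|_H\le c$. The argument $a$ is optional. If present, it must satisfy $a\in K\setminus\{0\}$ and $\langle s,a\rangle\le c\|a\|_H$.

Suppose $y_0\le1$ throughout and there are at most $m^2$ Updates. Then:

- **(F1)** $|\Psi|=O(d\log m)$, $\ \|s\|_{H^{-1}}=O(\sqrt d)$, and $m^{-O(1)}I\preceq H\preceq\rho^{-2}I$.
- **(F2)** For every $\delta$ with $\|\delta\|_H\le c$, some $\hat y\in K$ has $\|\hat y-(y+\delta)\|\le m^4\rho$ and $\|\hat y\|_H=O(\sqrt d)$.
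- **(F3)** An Update changes $H$ by some number $p$ of explicit rank-one terms, called *pivots*, with $p\ge1$ if $a$ is present. It takes $\tilde O((1+p)d^2)$ time. In terms of the old $s$ and $H$, it increases $\Psi$ by at least
$$\langle s,\delta\rangle-\tfrac14\|\delta\|_H^2+c'p.$$

*Proof.* Choose a small constant $\alpha$, then a much smaller constant $\tau$, and put $c=\tau/20$. Until the paragraph "Bounds", hidden constants do not depend on $\alpha$ or $\tau$.

**State.** We store a matrix $A$ with columns $a_1,\dots,a_N\in K$ and a small vector $\xi\in\mathbb R^N$. They *represent* the point $A(\mathbf 1+\xi)\in K$, which will stay close to $y$. Define
$$H=(AA^\top+\rho^2I)^{-1},\qquad P=A^\top HA,\qquad\sigma_j=P_{jj}.$$
Then $0\preceq P\preceq I$, $\ \sum_lP_{jl}^2\le\sigma_j$ and $\sum_j\sigma_j\le d$.

Let $h(\sigma)=3\alpha\,[1-(1-4\sigma/\alpha)_+^3]$. This function is $C^2$ and equals $3\alpha$ for $\sigma\ge\alpha/4$. It satisfies
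$$0\le h'\le36,\qquad\sigma|h''(\sigma)|\le72,\qquad h(\sigma)\ge36\sigma-144\sigma^2/\alpha.$$
Put
$$\mathcal L=\tfrac12\log\det(I+\rho^{-2}AA^\top),\qquad\mathcal V=\mathcal L+\sum_jh(\sigma_j).$$
Let $\partial_j$ denote the derivative at $t=0$ under the scaling $a_j\mapsto e^ta_j$, and let $\gamma_j=\partial_j\mathcal V$. Define
$$\Psi=\mathcal V+\langle\gamma,\xi\rangle-\tfrac1{16}\|\xi\|^2-\tau^3N,\qquad s=HA(\gamma-\xi/8).$$

A state is *clean* if $\max_j\sigma_j\le\alpha$ and $\|\xi\|_\infty\le\tau^4$. Between Updates the state is clean and $N\le d\tau^{-8}$. Initially $\xi=0$, and there are $\lceil1/\alpha\rceil$ equal columns summing to $y$.

**Smoothness.** Differentiation gives $\partial_j\mathcal L=\sigma_j$ and
$$\partial_jP_{ll'}=(1_{l=j}+1_{l'=j})P_{ll'}-2P_{lj}P_{jl'}.$$
In particular $\sum_l|\partial_j\sigma_l|\le4\sigma_j$. Writing $h'_l=h'(\sigma_l)$ and $h''_l=h''(\sigma_l)$, we get
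$$\gamma_l=\sigma_l(1+2h'_l)-2\sum_{l'}h'_{l'}P_{ll'}^2,$$
$$\partial_j\gamma_l=(1+2h_l'+2\sigma_lh_l'')\,\partial_j\sigma_l-2\sum_{l'}h''_{l'}P_{ll'}^2\,\partial_j\sigma_{l'}-4\sum_{l'}h'_{l'}P_{ll'}\,\partial_jP_{ll'}.$$
Summed in absolute value over $l$, the first two terms are $O(\sigma_j)$. The last sum equals
$$1_{l=j}\sum_{l'}h'_{l'}P_{jl'}^2+h_j'P_{lj}^2-2P_{lj}\,\big(P\operatorname{diag}(h')P\big)_{lj}.$$
By Cauchy–Schwarz, its absolute values also sum to $O(\sigma_j)$. Hence
$$|\gamma_j|=O(\sigma_j),\qquad\|\partial_j\gamma\|_1=O(\sigma_j).\tag{2}$$
Integrating (2), and treating an absent column as a zero column, gives:

**(S)** If scaling, inserting or deleting one column changes $\mathcal L$ by $\Delta$, then it changes $\mathcal V$ by $O(|\Delta|)$, and it changes $\gamma$ by $O(|\Delta|)$ in $\ell_1$ norm.

We use four procedures.

**Move$(u)$.** Add $A^\top Hu$ to $\xi$. This vector has norm at most $\|u\|_H$, so $\Psi$ increases by at least $\langle s,u\rangle-\frac1{16}\|u\|_H^2$. The represented point changes by $u-\rho^2Hu$, which is within $\rho\|u\|_H$ of $u$.

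**Append$(a)$**, used when $\|a\|_H=\tau$ and $\|\xi\|_\infty\le3\tau$. Add the column $a$, with $\xi$-entry zero. Then $\mathcal L$ gains $\frac12\log(1+\tau^2)$.

The new column has $\sigma=\tau^2/(1+\tau^2)$. The old $\sigma_l$ decrease by a total of $\sum_l(a_l^\top Ha)^2/(1+\tau^2)\le\sigma$. So $\sum_lh(\sigma_l)$ loses at most $144\tau^4/\alpha$. By (S), the remaining terms lose $O(\tau^3)$. Thus $\Psi$ gains at least $\tau^2/3$.

**Clean**, used when $\max_j\sigma_j\le\frac32\alpha$ and $\|\xi\|_\infty\le3\tau$. It has two stages, and both preserve the represented point.

*Rescaling.* While $\|\xi\|_\infty>\tau^4$, choose $j$ maximizing $|\xi_j|$, multiply $a_j$ by $1+\xi_j$, and set $\xi_j=0$. Each column is scaled at most once, so all $\sigma_l$ stay below $2\alpha$.

By (2), one rescaling changes $\mathcal V$ by $\gamma_j\xi_j+O(\alpha\xi_j^2)$. It changes $\langle\gamma,\xi\rangle$ by $-\gamma_j\xi_j+O(\alpha|\xi_j|\,\|\xi\|_\infty)$. Since $|\xi_j|=\|\xi\|_\infty$, the potential gains at least $(\frac1{16}-O(\alpha))\xi_j^2\ge\tau^8/32$.

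*Splitting.* While some $\sigma_j>\alpha$, replace $a_j$ by two copies of $a_j/2$, both with entry $\xi_j$. As long as no half has been split again, $H$ is at most twice its value at the start of this stage. Unsplit columns therefore have $\sigma\le4\alpha$, and halves have $\sigma\le\alpha$. So no half is ever split again.

A split changes $\mathcal L$ by $\frac12\log(1-\sigma_j/2)\ge-2\alpha$. Both halves have $\sigma\ge\alpha/4$ and no other $\sigma_l$ decreases, so $\sum_lh(\sigma_l)$ gains at least $3\alpha$. By (S), the remaining terms lose $O(\tau)$. Thus $\Psi$ gains at least $\alpha/2$.

**Drop**, used in a clean state with $N>d\tau^{-8}$. Here $\sum_j\sigma_j\le\tau^8N$ and $\|A^\top s\|^2\le\|\gamma-\xi/8\|^2=O(\tau^8N)$. Choose $j$ minimizing $\sigma_j+\langle s,a_j\rangle^2$. The minimum is $O(\tau^8)$.

Put $t=(1+\xi_j)/(1-\sigma_j)$ and call Move$(ta_j)$. Afterwards $1+\xi_j=t$. Now delete column $j$. In total the represented point changes by at most $\rho$. The Move loses $O(\tau^4)$, and by (S) the deletion gains at least $\tau^3-O(\tau^8)$. Thus $\Psi$ gains at least $\tau^3/2$. The precondition of Clean holds afterwards.

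**The Update.** Scale $a$ so that $\|a\|_H=\tau$, or put $a=0$ if it is absent. Call Move$(\delta-a)$, then Append$(a)$ if $a\ne0$, then Clean. While $N>d\tau^{-8}$, call Drop and Clean.

If $a$ is present, the Move and the Append together gain at least
$$\langle s,\delta\rangle-\tfrac18\|\delta\|_H^2+\big(\tfrac13-\tfrac18-\tfrac1{20}\big)\tau^2.$$
Every append, rescaling, split and drop changes $AA^\top$, and hence $H$, by a rank-one term. These are the pivots. Each gains a positive constant, which proves the inequality in (F3).

**Bounds.** Between Updates we have $N=O(d)$. Hence $\|s\|_{H^{-1}}\le\|\gamma-\xi/8\|=O(\sqrt d)$ and $\Psi\ge-O(d)$.

As long as the represented point has $0$-th coordinate at most $2$, we have $\|A\|\le m^{O(1)}$, and so $\Psi\le O(d\log m)$. An Update then has $O(d\log m)$ pivots, and $N=O(d\log m)$ during it. Each Move introduces an error of at most $\rho$. The total error is therefore $O(m^2d\rho\log m)=o(m^4\rho)$, which keeps the $0$-th coordinate below $2$. This proves (F1).

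For (F2), take $\hat y=A(\mathbf 1+\xi+A^\top H\delta)$. Finally, after a pivot the Sherman–Morrison formula updates $H$ and $P$ in $O((N+d)^2)$ time. The explicit formulas then give $\gamma$ and $s$ in the same time. ∎

## 4. A Gaussian certificate

Fix a summand $i$. We regard vectors in $\mathbb R^{V_i}$ as vectors in $\mathbb R^{\{0\}\cup V_i}$ with $0$-th coordinate zero. Define
$$\phi(z)=\min_{b\in B_i}\langle z,(1,b)\rangle,$$
and call $z$ *valid* if $\phi(z)\ge0$.

A *query* at $z$ runs the greedy algorithm. It either confirms validity or returns $a=(1,b)$ with $b\in B_i$ and $\langle z,a\rangle<0$. In the second case,
$$\|z-s\|_{H^{-1}}\le c\quad\Longrightarrow\quad\langle s,a\rangle\le c\|a\|_H.\tag{3}$$
So a failed query near $s$ supplies a legal argument for Update.

The next lemma is the main use of submodularity. Its proof follows the Gaussian interpolation proof of the Slepian and Sudakov–Fernique inequalities.

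**Lemma 4.** Let $G$ be a centered Gaussian vector, and suppose $\|s\|$ and $\mathbb E\|G\|^2$ are at most $m^{O(1)}$. Suppose that $s+G$ and $s-G$ are both valid with probability at least $3/4$. If $x\in\mathbb R^{V_i}$ satisfies
$$|x_u-x_v|\le\frac1{2L}\sqrt{\mathbb E(G_u-G_v)^2}\qquad\text{for all }u,v\in V_i,$$
then $\phi(s+x)+\phi(s-x)\ge-2$.

*Proof.* Apply (T3) to $\{z:s\pm z\text{ are valid}\}$. It shows that $s+G/L$ is invalid with probability at most $3^{-L/2}$. By Cauchy–Schwarz, $\mathbb E\phi(s+G/L)\ge-1$.

We have $\phi(z)=z_0-\hat F_i(-z_{V_i})$, where $\hat F_i$ is the Lovász extension. By its level-set formula, $\hat F_i$ is submodular on the lattice $\mathbb R^{V_i}$, and $\hat F_i(z+t\mathbf 1)=\hat F_i(z)+tF_i(V_i)$.

Let $\tilde\phi$ be the convolution of $\phi$ with a narrow Gaussian. Its Hessian is bounded, vanishes in row $0$, has nonnegative off-diagonal entries, and has zero row sums. Therefore
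$$\nabla^2\tilde\phi=-\sum_{u<v}\omega_{uv}\chi_{uv}\chi_{uv}^\top\qquad\text{for functions }\omega_{uv}\ge0.$$
Let $\zeta$ be an independent standard normal variable, and put $Z_t=s+\sqrt t\,G/L+2\sqrt{1-t}\,\zeta x$. Gaussian integration by parts gives
$$\frac d{dt}\mathbb E\tilde\phi(Z_t)=-\frac12\sum_{u<v}\mathbb E[\omega_{uv}(Z_t)]\Big(\frac{\mathbb E(G_u-G_v)^2}{L^2}-4(x_u-x_v)^2\Big)\le0.$$
Letting the smoothing vanish, we obtain $\mathbb E\phi(s+2\zeta x)\ge\mathbb E\phi(s+G/L)\ge-1$.

The function $R(t)=\phi(s+tx)+\phi(s-tx)$ is even and concave, and $\mathbb E|2\zeta|\ge1$. Hence $R(1)\ge R(\mathbb E|2\zeta|)\ge\mathbb ER(2\zeta)\ge-2$. ∎

## 5. The algorithm

We maintain vectors $w_i\in\mathbb R^{V_i}$, initially greedy vertices of $B_i$, and drive $w=\sum_iw_i$ towards $w^*$.

We run (T4) with $\eta=\kappa L^{-16}$ on the vertex set $V\cup\{\star\}$. There are two kinds of edges.

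- Each summand $i$ owns some edges inside $V_i$. A unit of flow on such an edge $e$ adds $\chi_e$ to $w_i$.
- Each $v\in V$ has a *root edge* $(\star,v)$.

A circulation satisfies $\sum_e\Delta_e\chi_e=0$, so it changes $w_v$ by exactly its flow on $(\star,v)$.

Before deleting an edge we read and record its flow, so deletions do not change $w$ or any $w_i$. To *reset* an edge is to delete it and reinsert it with a new gradient.

### 5.1 One summand

We omit the index $i$ except on $w_i$, $V_i$ and $B_i$. Put
$$k=k_i,\qquad\theta=L^{-5}k^{-1/2},\qquad q=\kappa\theta/L^2.$$

**Base frame.** The summand has a frame $(y,H,s,\Psi)$ for $X=B_i$, initialized at $(1,w_i)$. Its *pending displacement* is $\delta=(1,w_i)-y$. Every Update of this frame is called with this $\delta$ and starts a new *epoch*.

The summand also has a weight $\beta$, initially $k^2$. The weight is doubled after every $kL^2$ Updates of the base frame.

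**Start of an epoch.** Delete the summand's old edges and do the following.

1. Apply (T2) to the metric $\|\chi_{uv}\|_H$, obtaining a set $E^0$ of pairs. Put $\nu_e=\chi_e/\|\chi_e\|_H$. For independent standard normal variables $\zeta_e$, define
$$G=\sum_{e\in E^0}\zeta_eH\nu_e,\qquad D(u,v)^2=\mathbb E(G_u-G_v)^2=\sum_{e\in E^0}(\chi_{uv}^\top H\nu_e)^2.$$
2. For $L$ independent samples of $G$, query $s\pm G/(L^2\sqrt k)$. If a query returns a vector $a$, call $\mathrm{Update}(0,a)$, which starts a new epoch.
3. Compute a set $E^1$ of at most $kL$ pairs that is a spanner of stretch at most $L$ for $D$. Insert each $e\in E^1$ into the graph, with
$$\ell_e=\beta\theta D(e),\qquad g_e=-\beta\langle s-H\tilde\delta,\chi_e\rangle.\tag{4}$$
Here $\tilde\delta$ is an approximation of $\delta$, defined below and initially zero.

The metric $D$ is Euclidean, given by $k$ explicit points in dimension at most $kL$. So a Johnson–Lindenstrauss projection followed by (T2) finds $E^1$ w.h.p. in $\tilde O(k^2)$ time.

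The two-edge paths in $E^0$ express each $\chi_{uv}$ as $\sum_ef_e\nu_e$, with at most two nonzero coefficients and $\|f\|_1\le L\|\chi_{uv}\|_H$. Taking the $H$-inner product with $\chi_{uv}$ gives
$$\|\chi_{uv}\|_H\le L\,D(u,v).\tag{5}$$
By routing the epoch's flow on $E^1$ along these paths, we write $\delta=\sum_{e\in E^0}f_e\nu_e$.

**Refresh.** The summand is *refreshed* once its edges have been reported at least $k$ times since the previous refresh or the start of the epoch.

At the $j$-th refresh of the epoch, read all its edges and compute the current coefficient vector $f^{(j)}$. Let $j'$ be $j$ with its lowest binary 1 cleared. Starting from $f^{(0)}=\tilde f^{(0)}=0$, put
$$\tilde f^{(j)}=\tilde f^{(j')}+\mathrm{Round}\big(f^{(j)}-f^{(j')}\big),\qquad\tilde\delta=\sum_e\tilde f_e^{(j)}\nu_e.$$
Round sends each coordinate to one of the two adjacent multiples of $q$, independently and without bias, using fresh randomness.

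If $\|\tilde\delta\|_H\ge c/4$, call $\mathrm{Update}(\delta)$. Otherwise reset all edges of $E^1$ according to (4).

**Auditor.** The algorithm runs in phases. In each phase a global clock $t$ runs from $0$ to $1$. At the start of a phase the summand initializes a second frame $(y',H',s',\Psi')$ at $y'=0$. This frame is its *auditor*. Its set $X$ consists of the valid vectors of norm at most $\rho^{-2}$. Define
$$z=s-2H\tilde\delta,\qquad\hat z=(1,\beta z),\qquad\delta'=\int\hat z\,dt,\qquad M=\int\|\hat z\|_{H'}\,dt,$$
where the integrals run from the auditor's last Update or initialization.

The summand is *ready* if $\langle s',\hat z\rangle>c\|\hat z\|_{H'}$. While it is not ready, query $z$:

- If $z$ is valid, call $\mathrm{Update}(\delta',\hat z)$ on the auditor.
- If the query returns $a$, call $\mathrm{Update}(\delta,a)$ on the base frame.

### 5.2 A phase

A phase has a parameter $\mu$. The first phase has $\mu=(mU)^2$. We halve $\mu$ after each phase and stop after the first phase with $\mu\le m^{-8}$.

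At the start of a phase, reinsert each root edge $(\star,v)$ with length $\mu^{-1/2}$ and gradient $w_v/\mu$. Then repeatedly make all summands ready and call Step.

- **If a circulation is added,** reset each reported root edge to the current gradient $w_v/\mu$, and perform the refreshes that are due. The clock does not move.
- **If the answer is stuck,** advance the clock until $t=1$ or some summand has $M=c$. In the latter case call $\mathrm{Update}(\delta')$ on its auditor.

When $t=1$, call $\mathrm{Update}(\delta')$ on every auditor and end the phase.

## 6. Proof of Theorem 1

Let $W=\sum_i\beta_ik_i$. It never decreases, and it starts at $W_0=\sum_ik_i^3\le m^3$.

We analyze any initial part of the run in which $W\le4W_0$, each frame has had at most $m^2$ Updates, and there have been at most $m^4$ graph operations. Section 6.3 derives stronger bounds on all three quantities, so by induction these conditions hold throughout.

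Each random event used below holds w.h.p. conditionally on the past, and there are polynomially many such events. We assume that all of them hold.

### 6.1 Accuracy and legality

**Lemma 5.** At all times, including while a circulation is being added, every summand satisfies
$$|\chi_{uv}^\top H(\delta-\tilde\delta)|\le\tfrac12\kappa\theta D(u,v)\quad\text{for all }u,v,\qquad\|\delta-\tilde\delta\|_H\le2L^{-5}.$$
A refresh changes $\tilde O(1)$ coordinates of $\tilde f$, amortized over the epoch.

*Proof.* Suppose the last refresh was the $j$-th. Before the current Step there have been fewer than $k$ reports since then. Each accounts for a change of at most $2\eta$ in $\ell_e\varphi_e$. Hence the flow added since that refresh satisfies
$$\sum_{e\in E^1}\ell_e|\varphi_e|\le(kL+2k+1)\eta\le2kL\eta.$$
By (5), a unit of flow on $e$ changes $f$ by at most $L^2D(e)=L^2\ell_e/(\beta\theta)$ in $\ell_1$ norm. Since $\beta\ge k^2$,
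$$\|f-f^{(j)}\|_1\le\frac{2kL^3\eta}{\beta\theta}\le q.\tag{6}$$
This drift contributes at most $qLD(u,v)$ and $q$ to the two errors in the lemma.

The vector $\tilde f^{(j)}-f^{(j)}$ is a sum of at most $L$ rounding errors. Conditionally on the past, each such error $\epsilon$ has independent mean-zero coordinates bounded by $q$. For any fixed vector $x$, Hoeffding's inequality gives w.h.p.
$$\Big|\sum_e\epsilon_e\,x^\top H\nu_e\Big|\le q\sqrt L\,\Big(\sum_e(x^\top H\nu_e)^2\Big)^{1/2}.$$
Apply this to every $\chi_{uv}$ and to an $H$-orthonormal basis. The rounding errors then contribute at most $qL^{3/2}D(u,v)$ and $qL^2\sqrt k$. Substituting the value of $q$ proves both bounds.

By (6) and a Chernoff bound, the $j$-th rounded vector has $O(j-j'+L)$ nonzero coordinates w.h.p. It enters $\tilde f$ once and leaves at most once. Since $\sum_{j\le J}(j-j')=O(J\log 2J)$, the last claim follows. ∎

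**All Updates are legal.** Whenever a Step or a readiness check is made, $\|\tilde\delta\|_H<c/4$. So Lemma 5 gives $\|\delta\|_H\le c$ at all times. Also $\|z-s\|_{H^{-1}}\le c/2$ whenever $z$ is queried.

The Gaussian tail bound in an $H$-orthonormal basis gives $\|G\|_{H^{-1}}\le L\sqrt k$ w.h.p. Thus (3) applies to every failed query.

For the auditor, $\|\delta'\|_{H'}\le M\le c$ and $y_0'\le1$. By (F1), $\|\beta z\|=O(m^4/\rho)\le\rho^{-2}$, so a valid $z$ puts $\hat z$ in its cone. Finally, (F1), (F2) and (5) give the polynomial bounds required by (T4).

### 6.2 The potential

Define
$$\Gamma=\tfrac12\|w\|^2-\tfrac12\|w^*\|^2,\qquad\Phi=\frac\Gamma\mu-\sum_i\beta_i\Big(\Psi_i+\langle s_i,\delta_i\rangle-\tfrac12\|\delta_i\|_{H_i}^2\Big).$$
By (F1),
$$|\Phi-\Gamma/\mu|=O(W\log m).\tag{7}$$

Normalize the point given by (F2) to the form $\bar y_i=(1,\bar w_i)$, and put $\bar w=\sum_i\bar w_i$. Then
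$$\bar w_i\in B_i,\qquad\|\bar y_i\|_{H_i}=O(\sqrt{k_i}),\qquad\|w-\bar w\|=O(m^5U\rho).\tag{8}$$
In particular $\|w\|=O(mU)$ and $\Gamma\ge-\mu$.

**Lemma 6.** A Step that adds a circulation decreases $\Phi$ by at least $\kappa\eta/2$. An Update of base frame $i$ with $p$ pivots decreases $\Phi$ by $\Omega(\beta_i(1+p))$.

*Proof.* View $\Gamma/\mu$ as a function of the flows on root edges, and the rest of $\Phi$ as a function of the flows on the summands' edges.

On a summand's edge the derivative is $-\beta\langle s-H\delta,\chi_e\rangle$. By Lemma 5 this is within $\kappa\ell_e/2$ of $g_e$. On a root edge the derivative is $w_v/\mu$, which is within $2\eta\ell_e\le\kappa\ell_e/2$ of $g_e$. Both estimates hold throughout the Step. So $\Phi$ changes by at most
$$\langle g,\Delta\rangle+\frac\kappa2\sum_e\ell_e|\Delta_e|\le-\frac{\kappa\eta}2.$$

An Update leaves $w$ unchanged and resets $\delta$ to zero. By (F3), it decreases $\Phi$ by at least $\beta(\frac14\|\delta\|_H^2+c'p)$. Either $p\ge1$, or the Update was caused by a refresh, in which case $\|\delta\|_H\ge c/5$. ∎

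Within a phase, $\Phi$ can increase only when a weight doubles. Doubling $\beta_i$ adds $\beta_ik_i$ to $W$ and $O(\beta_ik_i\log m)$ to $\Phi$. So all doublings together add $O(W\log m)$ to $\Phi$.

**Lemma 7.** At the end of a phase, $\Gamma/\mu=O(W\log m)$.

*Proof.* Fix a decomposition $w^*=\sum_iw_i^*$ with $w_i^*\in B_i$, and put $y_i^*=(1,w_i^*)$.

Consider a moment when Step answers stuck. Linear programming duality gives vertex potentials $\pi$, with $\pi_\star=0$, such that $|g_e+\langle\pi,\chi_e\rangle|\le\ell_e$ on every edge. The algorithm does not need to compute them.

The root edges give $|w_v/\mu-\pi_v|\le2\mu^{-1/2}$. Hence
$$\Gamma=\langle w,w-w^*\rangle-\tfrac12\|w-w^*\|^2\le\mu\langle\pi,w-w^*\rangle+\tfrac12\|w-\mu\pi\|^2\le\mu\big(\langle\pi,w-w^*\rangle+2n\big).$$
They also give $\|\pi\|=O(m^9U)$. So by (8),
$$\Gamma/\mu\le2n+1+\sum_i\langle\pi,\bar w_i-w_i^*\rangle.\tag{9}$$

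Fix a summand, and define $x\in\mathbb R^{V_i}$ by requiring
$$\pi=\tfrac\beta2(z+s+x)\quad\text{on }V_i.$$
Since $z+s=2(s-H\tilde\delta)$, equation (4) gives $|x_u-x_v|\le2\theta D(u,v)$ on $E^1$. By the spanner property, all pairs satisfy
$$|x_u-x_v|\le2L\theta D(u,v)\le\frac1{2L}\cdot\frac{D(u,v)}{L^2\sqrt k}.$$

The current epoch passed its $L$ Gaussian tests. If $G/(L^2\sqrt k)$ violated the probability hypothesis of Lemma 4, this would happen with probability at most $(3/4)^L$. So we may apply Lemma 4, which gives
$$\langle s+x,y_i^*\rangle+\langle s-x,\bar y_i\rangle\ge-2.$$
Equivalently, $\langle s+x,\bar y_i-y_i^*\rangle\le2\langle s,\bar y_i\rangle+2$.

By (F1) and (8), both $\langle s,\bar y_i\rangle$ and $\langle z,\bar y_i\rangle$ are $O(k_i)$. The $0$-th coordinate of $\bar y_i-y_i^*$ is zero, so
$$\langle\pi,\bar w_i-w_i^*\rangle=\tfrac\beta2\langle z+s+x,\bar y_i-y_i^*\rangle\le O(\beta k_i)-\tfrac12\langle\beta z,y_i^*\rangle.$$
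Substituting in (9), we find that whenever the clock advances,
$$\Gamma/\mu\le O(W)-\tfrac12\sum_i\langle\beta_iz_i,y_i^*\rangle.\tag{10}$$

At the end of the phase, auditor $i$ is at the point $(1,\int_0^1\beta_iz_i\,dt)$. By (F2), this integral is within $m^4\rho$ of a valid vector. Thus
$$\int_0^1\langle\beta_iz_i,y_i^*\rangle\,dt\ge-1.$$
Integrating (10) shows that $\Gamma/\mu=O(W)$ at some moment of the phase. At that moment $\Phi\le O(W\log m)$, by (7). During the rest of the phase $\Phi$ increases by $O(W\log m)$. A second application of (7) finishes the proof. ∎

### 6.3 Counting

Initially $\Phi\le O(W\log m)$, and always $\Phi\ge-O(W\log m)$. By Lemma 7, halving $\mu$ increases $\Phi$ by $O(W\log m)$, and there are $O(\log m)$ phases. So the decreases in Lemma 6 total $O(WL)$:
$$\kappa\eta\cdot\#\{\text{circulations added}\}+\sum_{\text{base Updates}}\beta_i(1+p)=O(WL).\tag{11}$$

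**Base frames.** A doubling adds $\beta_ik_i$ to $W$ and follows $k_iL^2$ Updates at weight $\beta_i$. By (11), $W-W_0=O(W/L)$, so $W\le2W_0$. Each weight therefore doubles $O(\log m)$ times, and base frame $i$ has $\tilde O(k_i)$ Updates. Since $\beta_i\ge k_i^2$, equation (11) also bounds the time of all base Updates by $\tilde O(W_0)$.

**Auditors.** The clock advances only while all summands are ready, so $\langle s',\delta'\rangle\ge cM$. Also $\|\delta'\|_{H'}\le M\le c$. By (F3), an auditor Update increases $\Psi'$ by at least $\frac34cM+c'p$.

Except for the last Update of a phase, either $M=c$ or $p\ge1$. By (F1), auditor $i$ therefore has $O(k_i\log m)$ Updates and pivots per phase. These take $\tilde O(k_i^3)$ time in total.

**Evaluations.** An epoch makes at most $2L$ Gaussian queries. Every other query causes an Update of one of the two frames. So summand $i$ is queried $\tilde O(k_i)$ times, which takes $\tilde O(k_i^2)$ evaluations of $F_i$.

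**Graph operations.** By (11), $m^{o(1)}W_0$ circulations are added. Each has weighted length at most $\eta$, and each report accounts for at least $\eta/2$ of this length. So there are at most twice as many reports as circulations.

A refresh uses $\tilde O(k_i)$ graph operations, which we charge to its $k_i$ reports. An epoch uses $\tilde O(k_i)$ further operations, and the start of a phase uses $O(n)$. Every stuck answer is followed by an auditor Update. Altogether there are $m^{o(1)}W_0$ graph operations, and by (T4) they take $m^{o(1)}W_0$ time.

These bounds close the induction announced at the start of Section 6.

**Remaining arithmetic.** Starting an epoch takes $\tilde O(k_i^2)$ time.

For each summand we also maintain the product $H'\iota H$, where $\iota$ prepends a zero coordinate. A pivot in either frame updates this product in $O(k_i^2)$ time. At the start of a phase it is immediate, because $H'=\rho^{-2}I$.

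After an Update, we recompute $H\tilde\delta$, $\hat z$ and $H'\hat z$ in $O(k_i^2)$ time. Changing one coordinate of $\tilde f$ changes two coordinates of $\tilde\delta$, so the stored matrices update these three vectors in $O(k_i)$ time. By Lemma 5, a refresh takes amortized $\tilde O(k_i)$ time, including the new gradients and the readiness test.

The integrands defining $\delta'$ and $M$ are piecewise constant. We touch a summand only when it is reported, refreshed or updated, and we keep in a heap the clock times at which each $M$ will reach $c$. The total time, apart from evaluations, is thus $m^{o(1)}W_0=m^{o(1)}\sum_ik_i^3$.

### 6.4 Output

After the last phase, Lemma 7 gives $\Gamma=O(m^{-5}\log m)$. Since $\bar w$ lies in the base polytope of $F$, optimality of $w^*$ gives
$$\|\bar w-w^*\|^2\le\|\bar w\|^2-\|w^*\|^2.$$
Together with (8), this yields $\|w-w^*\|=o(m^{-2})$.

Distinct fractions with denominator at most $n$ differ by at least $n^{-2}$. So rounding each $w_v$ by continued fractions recovers $w^*$ exactly, and (T1) gives the minimal minimizer. This proves Theorem 1. ∎

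## 7. Proof of Theorem 2

We use the classical divide-and-conquer method for parametric cuts, as in [1, 13].

Choose $\Lambda=m^{O(1)}$ such that $\psi_v'(\Lambda)\ge2rU+2$ and $\psi_v'(-\Lambda)\le-2rU-2$ for all $v$. Put $Z=\lceil4n/\varepsilon\rceil$. Choose a uniform grid $-\Lambda=\lambda_0<\dots<\lambda_J=\Lambda$, with $J=m^{O(1)}$ a power of two, such that each $\psi_v'$ varies by at most $1/Z$ in each cell. Let $S_j$ be the minimal minimizer of
$$F^{(j)}(S)=ZF(S)+\sum_{v\in S}\lfloor Z\psi_v'(\lambda_j)\rfloor.$$

Then $S_0=V$ and $S_J=\emptyset$. For $j<l$, monotonicity of the penalties and submodularity give
$$F^{(l)}(S_l\cap S_j)-F^{(l)}(S_l)\le F^{(j)}(S_l\cap S_j)-F^{(j)}(S_l)\le F^{(j)}(S_j)-F^{(j)}(S_j\cup S_l)\le0.$$
Hence $S_l\subseteq S_j$.

Suppose $S_a$ and $S_b$ are known, and let $j=(a+b)/2$. Then $S_j\setminus S_b$ is the minimal minimizer of $T\mapsto F^{(j)}(S_b\cup T)$ over $T\subseteq S_a\setminus S_b$. We bisect recursively, discarding intervals with $S_a=S_b$.

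At one level of the recursion, the sets $S_a\setminus S_b$ partition $V$. All subproblems of that level therefore form a single instance of Theorem 1. In this instance each $F_i$ is replaced by minors whose support sizes sum to $k_i$, and the penalties add $n$ singleton summands. Evaluating a minor takes $O(1)$ evaluations of $F_i$ and $O(k_i)$ time. Each of the $O(\log m)$ levels thus obeys the claimed bounds.

Return $x_v=\max\{\lambda_j:v\in S_j\}$. For $\lambda\in(\lambda_{j-1},\lambda_j]$ we have $\{v:x_v\ge\lambda\}=S_j$. On every set, $F^{(j)}/Z$ differs from the objective at $\lambda$ by at most $2n/Z\le\varepsilon/2$. So $S_j$ is $\varepsilon$-optimal. For $\lambda\le-\Lambda$ and $\lambda>\Lambda$, the returned sets are $V$ and $\emptyset$ respectively, and they are exactly optimal. ∎
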